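\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\D}{\mathbb D}\newcommand{\HH}{\mathbf H}
\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\OG}{O}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}

\title{A Noether--Lefschetz theorem with finite coefficients}
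\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the primes $p\nmid N$ for which special divisors and the Hodge class span the second cohomology modulo $p$ of an orthogonal modular variety of level $N$ and dimension at least seven. The exceptions are the divisors of $\ell^2-1$ for primes $\ell\mid N$. They are also exactly the primes away from $N$ at which the Schur multiplier and the Brauer group have torsion. No splitting of the lattice is assumed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Borcherds products \cite{Bo98} give linear relations among the special divisors of an orthogonal modular variety. Two questions decide how much of the geometry they control. The first is whether they give all relations. This is the converse problem, answered by Bruinier \cite{Br02,Br14} and by Metzler \cite{Me} under splitting assumptions on the lattice. The second is whether special divisors give all classes of degree two. With rational coefficients this is the Noether--Lefschetz conjecture, which Bergeron, Li, Millson and Moeglin \cite{BLMM} proved by means of Arthur's classification; see also \cite{LY}.

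These arguments use harmonic forms. They do not see classes with finite coefficients that fail to lift to characteristic zero. Such classes account for the Brauer group of the variety and for the torsion in the Schur multiplier of the arithmetic group. We decide when they exist.

Let $(L,Q)$ be an even lattice of signature $(n,2)$, with dual $L'$, connected Hermitian domain $\D$ and discriminant kernel $\Gamma(L)\le\OG^+(L)$. Let $\Gamma(N)$ be the subgroup acting trivially on $L/NL$, and put $Y_L(N)=\Gamma(N)\backslash\D$. A \emph{special divisor} is the image of $v^\perp\subset\D$ for a rational vector $v$ of positive norm. The \emph{Hodge class} $\omega$ is the class of the line bundle of modular forms of weight one. Our main result is the following (cf.\ Subsections \ref{ss:general} and \ref{ss:exceptional}).

\begin{thm}\label{thm:main}
Let $L$ be any even lattice of signature $(n,2)$ with $n\ge7$. Let $N$ be a positive multiple of $24\det L$ and $p\nmid N$ a prime. The following are equivalent.
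\begin{enumerate}
\item[i)] $H^2(Y_L(N),\F_p)$ is spanned by $\omega$ and the special divisors.
\item[ii)] $H_2(\Gamma(N),\Z)$ has no $p$-torsion.
\item[iii)] The Brauer group of the complex variety $Y_L(N)$ has no $p$-torsion.
\item[iv)] $p$ does not divide $\ell^2-1$ for any prime $\ell\mid N$.
\end{enumerate}
\end{thm}

By transfer, i)--iii) pass to every congruence group containing $\Gamma(N)$ with index prime to $p$. The number $\ell^2-1$ is the order of $K_3(\F_\ell)$. Calegari \cite{Cal} found the analogous link between $K_3$ and the second homology of congruence subgroups of $\SL_m(\Z)$ in the stable range. We do not determine the size of the torsion at the exceptional primes, and we do not treat primes dividing $N$.

Earlier integral results concern abelianisations \cite{GHS} and the Picard group of the moduli stack of K3 surfaces as an abstract group \cite{DFV}. The torsion-freeness theorems of Lan and Suh \cite{LS} for Shimura varieties require sufficiently regular coefficients.

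\subsection*{The Kudla--Millson lift}

For $\mu\in L'/L$ and $m>0$, let $Z(\mu,m)$ be the sum of the $v^\perp$ with $v\in L+\mu$ and $Q(v)=m$. By \cite{KM,Bo99}, a class $z\in H_2(\Gamma(L),\Z)$ gives a modular form
\[
\Theta(z)=-\omega(z)\,\mathfrak e_0+\sum_{\mu}\sum_{m>0}\bigl(Z(\mu,m)\cdot z\bigr)e^{2\pi im\tau}\mathfrak e_\mu
\]
of weight $1+n/2$ for the Weil representation. For a subring $R\subset\Q$, let $M^0_L(R)$ be the module of such forms with coefficients in $R$ and constant term in $R\mathfrak e_0$. The converse theorem says that $\Theta$ is rationally onto. We deduce Theorem \ref{thm:main} from the following statement about an auxiliary family of lattices (cf.\ Subsection \ref{ss:split}).

\begin{thm}\label{thm:split}
Assume that $L$ splits two hyperbolic planes, $n\ge5$ and $p\nmid6\det L$. Then $H^2(\Gamma(L)\cap\SO(L),\F_p)$ is spanned by $\omega$ and the $Z(\mu,m)$. Moreover,
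\[
\Theta\colon H_2(\Gamma(L),\Z_{(p)})\longrightarrow M^0_L(\Z_{(p)})
\]
is an isomorphism.
\end{thm}

The definite complement of the two planes is arbitrary here. This is essential, because we shall rescale it by high powers of $N$.

Metzler recovers a cusp form from the periods of its lift over special divisors. We likewise recover a class from its restrictions to subvarieties, but we use products of two modular curves. Sections \ref{sec:symbols} and \ref{sec:invariant} show that these restrictions determine a class modulo $\omega$, even if their levels must avoid finitely many primes. Section \ref{sec:galois} deduces that every class is Galois invariant modulo $\omega$. The Eichler--Shimura relation then imposes a Hecke symmetry, similar to the one by which Heim and Murase \cite{HM} characterise Borcherds products. Section \ref{sec:FJ} attaches Fourier--Jacobi coefficients to a class modulo $p$. The first coefficient is that of a Heegner divisor, and the Hecke symmetry determines the others. The proof uses neither \cite{BLMM} nor Arthur's classification.

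\section{Orthogonal setting}

Throughout, $p\ge5$ is prime, $k=\overline{\F}_p$ and $A=\Q_p/\Z_p$. We assume $n\ge5$, so that $V=L\otimes\Q$ has Witt index two. Quotients of $\D$ are taken as orbifolds. Cohomology of topological groups is continuous cohomology.

\subsection{Congruence subgroups}

For a field $F\supset\Q$, let $G(F)\le\SO(V_F)$ be the kernel of the spinor norm. By strong approximation, $G(\Q)$ is dense in the restricted product $G(\A_f)$. Hence $G(\A_f)$ acts smoothly on
\[
\HH(M)=\varinjlim_\Delta H^2(\Delta,M),\qquad M\in\{\F_p,k,A\},
\]
where $\Delta$ runs over the congruence subgroups of $G(\Q)$. By Kneser's congruence subgroup theorem \cite{Kn}, every homomorphism from $\Delta$ to a finite $p$-group kills a congruence subgroup. So the corresponding limit of $H^1$ vanishes. For an open subgroup $\cG\le G(\A_f)$, the Hochschild--Serre spectral sequence therefore gives an exact sequence
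\begin{equation}\label{eq:HS}
H^2(\cG,M)\to H^2(G(\Q)\cap\cG,M)\to\HH(M)^{\cG}\to H^3(\cG,M).
\end{equation}

\subsection{Two hyperbolic planes}

A \emph{frame} is a tuple $(x,y,x',y')$ of isotropic vectors with $(x,x')=(y,y')=1$ and all other products zero. From here to the end of Subsection \ref{ss:split} we assume
\[
L=2U\oplus L_0,\qquad p\nmid6\det L,\qquad \Gamma=\Gamma(L)\cap\SO(L),
\]
where $2U$ is spanned by a frame $(e,f,e',f')$. Put $P=\langle e,f\rangle$ and $P'=\langle e,f'\rangle$. The reflection $\iota\in\Gamma(L)$ in $f+f'$ exchanges $P$ and $P'$ and fixes every $Z(\mu,m)$. We write $E(x,z)$ for the Eichler transvection attached to an isotropic $x$ and $z\perp x$.

The group $\Gamma\cap G(\Q)$ has $2$-power index in $\Gamma$. Its closure is $K=\prod K_\ell$, where $K_\ell$ is the discriminant kernel of $L\otimes\Z_\ell$ in $G(\Q_\ell)$.

\begin{lemma}\label{lem:K}
$H^1(K_\ell,A)=0$ for all $\ell$, and $H^2(K_\ell,A)=0$ for $\ell\ne p$.
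\end{lemma}

\begin{proof}
The group $K_p$ is perfect \cite{Kl}. For $\ell\neq p$, let $K_\ell$ act on $L/(L\cap\ell L')$, which is the reduction of the unimodular Jordan component. The kernel is pro-$\ell$. The image is normal of $2$-power index in the orthogonal group of this space or, for $\ell=2$, possibly in its symplectic group. The dimension is at least four, so the abelianisation and the Schur multiplier of the image are $\{2,3\}$-groups.
\end{proof}

A \emph{split space} is a subspace $W\subset V$ spanned by a frame. An example is $W_0=2U\otimes\Q$. We have $\operatorname{Spin}(W)=\SL_2\times\SL_2$. For a finite set $S$ of primes, $W$ is \emph{$S$-integral} if $L\cap W$ is unimodular at every prime of $S$. A class $\alpha\in\HH(k)$ restricts to
\[
\alpha_W\in\HH^1\otimes\HH^1,
\]
where $\HH^1$ is the limit of $H^1(\,\cdot\,,k)$ over the congruence subgroups of $\SL_2(\Q)$.

\begin{de}
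Let $q\ne p$ be prime. A character $\chi_1\colon C_1\to k^\times$ of an open pro-$q$ subgroup of $\SL_2(\Q_q)$ not containing $-1$ is \emph{cuspidal} if it is non-trivial on the intersection of $C_1$ with the unipotent radical of every Borel subgroup. A product $\chi=\chi_1\otimes\chi_2$ of two such characters is also called cuspidal, and $e_\chi$ denotes its projector. We call $\alpha_W$ \emph{$q$-degenerate} if $e_\chi\alpha_W=0$ for every cuspidal $\chi$.
\end{de}

By Mackey's formula, a cuspidal character occurs in no principal series.

\section{Modular symbols}\label{sec:symbols}

We use modular symbols in the sense of Ash and Rudolph \cite{AR}, on a subgraph of the Tits building. Twisting by a cuspidal character removes all boundary terms.

\subsection{A graph of isotropic flags}

Let $N_0>1$ be an integer, $R$ the ring of rational numbers with denominator prime to $N_0$, and
\[
\Lambda_0=N_0L_0\otimes R,\qquad\Lambda=(2U\otimes R)\oplus\Lambda_0 .
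\]
For $\ell\mid N_0$, the quotient of $\Lambda/\ell\Lambda$ by its radical is $2U\otimes\F_\ell$. We call the images in these quotients \emph{reductions}.

Define a graph $\cB$ whose vertices are certain isotropic direct summands of $\Lambda$. They are the lines with non-zero reductions, and the planes whose reductions are planes lying all in the ruling of $P$ (type one) or all in the ruling of $P'$ (type two). The edges are the inclusions. A frame in $\Lambda$ with $\langle x,y\rangle$ of type one gives an \emph{octagon} in $\cB$, passing through the lines $x,y,x',y'$.

\begin{lemma}\label{lem:graph}
The graph $\cB$ is connected, and the octagons generate $H_1(\cB,\Z)$.
\end{lemma}

\begin{proof}
We adapt the reduction to rank one of Stein \cite{St} and Tavgen' \cite{Ta}. Number the vertices of the standard octagon as $v_i$, $i\in\Z/8$, with $v_0=Re$ and $v_1=P$. Let $E_i=E(x,\Lambda_0)$ if $v_i=Rx$, and $E_i=E(x,Ry)$ if $v_i=\langle x,y\rangle$. This group fixes $v_{i-2},\dots,v_{i+2}$. Let $T\le\OG(\Lambda)$ be the stabiliser of all the $v_i$, and let $\cE$ be generated by $T$ and the $E_i$.

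The group $\cE$ is transitive on lines and on octagons. Indeed, it contains the image of $\SL_2(R)^2$. Using this and $T$, we can give a line or a frame the same reductions as the standard one. Eichler transvections and $T$ then move its vectors to the standard ones in turn. Every edge lies in an octagon, and $\cE$ is generated by stabilisers of the $v_i$. So $\cB$ is connected.

Put $N_i=E_{i-1}E_iE_{i+1}$ and $M_i=\langle E_{i-2},E_{i+2},T\rangle$. Then $M_i$ normalises the groups $N_i$ and $N_{i+4}$, and
\begin{equation}\label{eq:gauss}
M_i=E_{i\pm2}\,E_{i\mp2}\,E_{i\pm2}\,T .
\end{equation}
For odd $i$ this is the Gauss decomposition of $\SL_2$ over a semilocal ring. For even $i$, the groups $E_{i\pm2}$ act trivially on the reductions. So $M_i$ lies in the big cell, and two unipotent factors suffice.

Attach a disc to each octagon, and lift the standard disc to the universal cover, with vertices $\tilde v_i$. The stabiliser of $v_i$ lifts uniquely to a group of automorphisms fixing $\tilde v_i$. These lifts agree on $T$. They agree on $E_j$ for $|i-j|\le2$, since $E_j$ fixes a path through those $v_i$. Hence the identities of the previous paragraph hold for the lifted groups, with which we now work.

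Put $Y_i=N_iN_{i+4}N_iM_i$. By \eqref{eq:gauss}, both $Y_i$ and $Y_{i+1}$ equal $E^+E^-E^+T$, where $E^+=E_{i-1}\cdots E_{i+2}$ and $E^-=E_{i+3}\cdots E_{i+6}$. So all $Y_i$ coincide. This set is stable under left multiplication by $T$ and by each $N_i$. It is therefore the whole group $\tilde\cE$ generated by the lifts.

Suppose that $g\in\tilde\cE=Y_i$ fixes $v_i$. Then its factor in $N_{i+4}$ fixes $v_i$ and is trivial. Thus $g$ fixes $\tilde v_i$. The vertices $v_{-1},v_0,v_1$ represent the three distinct vertex orbits, and the two edges between them represent the edge orbits. Hence $gv_i\mapsto g\tilde v_i$, for $|i|\le1$, is a section of the cover over $\cB$. So the complex is simply connected.
\end{proof}

\subsection{Restriction to split spaces}

\begin{lemma}\label{lem:wave}
Let $q\neq p$, and let $v$ be a vector in a smooth $k$-representation of $G(\Q_q)$ that is not fixed by $G(\Q_q)$. Then $e_\chi gv\ne0$ for some $g\in G(\Q_q)$ and some cuspidal character $\chi$ of a subgroup $C\le\SL_2(\Z_q)^2\subset\operatorname{Spin}(W_0)(\Q_q)$.
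\end{lemma}

\begin{proof}
View linear forms on $\mathfrak g=\bigwedge^2V_{\Q_q}$ as alternating forms. We first show that for every $X\neq0$ there is a split space $W$ over $\Q_q$ such that $X$ is non-zero on every isotropic plane in $W$. The set of such $X$ is open, and is stable under scalars and isometries.

This set contains $X_P=(e,\cdot)\wedge(f,\cdot)$. It is enough that $P$ project onto an anisotropic plane in $W$. To achieve this, choose an anisotropic plane in $W_0^\perp$, which has dimension at least three, and an anti-isometry of it into $W_0$. The graph is an isotropic plane, and Witt's theorem moves it to $P$.

A general $X\ne0$ is non-zero on some isotropic plane, say $\langle e',f'\rangle$. Scale $e',f'$ by $t$ and $e,f$ by $t^{-1}$, and divide the resulting form by $t^2$. As $|t|\to\infty$ it tends to a non-zero multiple of $X_P$. This proves the claim.

Now put $J_j=\exp(q^j\mathfrak k)$ for a small Lie lattice $\mathfrak k\subset\mathfrak g$. Each $J_j$ normally generates $G(\Q_q)$. So for arbitrarily large $j$, some translate $gv$ is fixed by $J_{j+1}$ but not by $J_j$. If $j$ is large compared with $a$, then $J_{j-a}/J_{j+1}$ is abelian. The vector $gv$ then has a non-zero component for a character
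\[
\exp Y\mapsto\psi\bigl(q^{-j-1}X(Y)\bigr),\qquad X\in\mathfrak k^\vee\smallsetminus q\mathfrak k^\vee,
\]
where $\psi$ has kernel $\Z_q$. Let $a\to\infty$, take a limit point of these $X$, and choose $W$ for it. The nilpotent elements in the two factors of $\mathfrak{so}(W)$ correspond to the isotropic planes of $W$. By compactness, for suitable large $a$ the character is cuspidal on the intersections of $J_{j-a}$ with these factors. Finally, conjugate $W$ to $W_0$ in $G(\Q_q)$.
\end{proof}

\begin{prop}\label{prop:detect}
Let $\alpha\in H^2(\Gamma,\F_p)$, let $S$ be a finite set of primes, and let $q\notin S\cup\{p\}$. Then $\alpha$ is fixed by $G(\Q_q)$ in $\HH(\F_p)$ if $\alpha_W$ is $q$-degenerate for all $W$ in one of these families:
\begin{enumerate}
\item[a)] all $S$-integral split spaces;
\item[b)] those containing $P$ or $P'$, provided $q\nmid2\det L$;
\item[c)] those containing $P$, provided no prime of $S\cup\{q\}$ divides $2\det L$.
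\end{enumerate}
\end{prop}

\begin{proof}
Suppose not, and apply Lemma \ref{lem:wave}. By strong approximation, $e_\chi\gamma\alpha\ne0$ for some $\gamma\in G(\Q)$ that lies in $K_\ell$ for all $\ell\ne q$. Take $N_0$ with prime divisors $S\cup\{q\}$ and divisible by a high power of $q$.

Let $\Delta\le G(\Q)\cap\Gamma(2U\oplus N_0L_0)$ consist of the elements that act on $2U\otimes\Z/N_0$ through $C$ at $q$ and trivially at the other primes. Let $\Delta_0$ be the kernel of this action. Its elements are congruent to $1$ modulo $N_0$ on $L$. So $\gamma\alpha$ is defined on $\Delta_0$, and $\chi$ is a character of the $q$-group $\Delta/\Delta_0$. Thus $e_\chi\gamma\alpha$ is a non-zero element of $H^2(\Delta,\chi^{-1})$.

The group $\Delta$ acts on $\cB$. For a plane $\langle x,y\rangle$ of $\cB$, the group $E(x,Ry)$ reduces at $q$ onto a full unipotent subgroup of one factor $\SL_2$. Hence $\chi$ is non-trivial on $\Delta\cap E(x,Ry)$. This subgroup is normal in the stabiliser of the plane and of every edge containing it. It also lies in the abelian unipotent radical of the stabiliser of $Rx$. So every vertex or edge stabiliser has an abelian normal subgroup on which $\chi\neq1$, and has no cohomology with coefficients in $\chi^{-1}$. It follows that
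\[
H^2(\Delta,\chi^{-1})=\Hom_\Delta(H_1(\cB,\Z),\chi^{-1}).
\]
Let $\varphi\neq0$ be the homomorphism corresponding to $e_\chi\gamma\alpha$.

Let $W$ be spanned by an octagon. Then $W$ and $\gamma^{-1}W$ are $S$-integral. The same formula holds for the part of $\Delta$ in $\operatorname{Spin}(W)$, acting on the flags in $W$, and that group maps onto $\Delta/\Delta_0$. Deepening its level away from $q$ preserves the formula. Deepening it at $q$ is injective on cohomology. Therefore $\varphi$ kills the octagon whenever $\alpha_{\gamma^{-1}W}$ is $q$-degenerate. In case a) this contradicts Lemma \ref{lem:graph}.

In cases b) and c), call a plane \emph{good} if it lies in $\gamma\Gamma\{P,P'\}$ or in $\gamma\Gamma P$, respectively. Then $\varphi$ kills every octagon containing a good plane. Given a frame $(x,y,x',y')$, the isotropic vector $w=x+y+x'-y'$ has unit product with its four members. Write $Rw=Rhe$ with $h$ a product of elements of the $E_i$. Then $h\in K_\ell$ for $\ell\mid N_0$.

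We claim that some line $w_0$ with the same reductions as $Rw$ lies in good planes of both types. It suffices to find $\delta\in\gamma\Gamma$, and $\delta'\in\Gamma$ fixing $e$ and $e'$, with the following property at every $\ell\mid N_0$. The flag $\delta(e,P)$ is close to $h(e,P)$, and $\delta\delta'P'$ (in case c), $\delta\delta'P$) is close to $hP'$. This can be solved locally. At $\ell\in S$ in case b), take $\delta=h$ and $\delta'=1$. At all other relevant primes $L$ is unimodular. There $K_\ell$ is transitive on isotropic flags, and its subgroup fixing $e,e'$ is transitive on the isotropic planes through $e$. Strong approximation for $V$ and for $\langle e,e'\rangle^\perp$ proves the claim.

Each plane of our octagon contains a unique line orthogonal to $w_0$. Coning from $w_0$ writes the octagon as a sum of four octagons through $w_0$. Each of these is a difference $c_1-c_2$ of two paths from $w_0$ to an opposite line, starting along planes of types one and two. Let $c_1^0,c_2^0$ be the corresponding paths starting along the good planes. Then
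\[
c_1-c_2=(c_1-c_2^0)-(c_1^0-c_2^0)+(c_1^0-c_2),
\]
and each term is an octagon with a good plane. So again $\varphi=0$.
\end{proof}

\begin{cor}\label{cor:allq}
If $\alpha\in H^2(\Gamma,\F_p)$ is fixed by $G(\Q_q)$ for one $q\ne p$, then it is fixed by $G(\Q_\ell)$ for all $\ell\ne p$.
\end{cor}

\begin{proof}
Let $\ell\ne p,q$, and let $\chi_1$ be a cuspidal character of $C_1\le\SL_2(\Q_\ell)$. Put $\cG=\SL_2(\Q_q)\times K'$, where $K'$ is a product of compact open subgroups away from $q$ whose factor at $\ell$ is a normal subgroup of $C_1$. The sequence
\[
H^1(\SL_2(\Q)\cap\cG,k)\to(\HH^1)^{\cG}\to H^2(\cG,k)
\]
is exact. The first map vanishes by the congruence subgroup property of $\SL_2(\Z[1/q])$ \cite{Se70}. The group $C_1$ acts trivially on the last term. So $e_{\chi_1}$ kills $(\HH^1)^{\SL_2(\Q_q)}$, and every $\alpha_W$ is $\ell$-degenerate. Apply Proposition \ref{prop:detect} a).
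\end{proof}

\section{Invariant classes}\label{sec:invariant}

We show that the classes in Corollary \ref{cor:allq} are multiples of $\omega$. A local lemma extends them to a group over $\Z_{(p)}$, and a global lemma controls the second homology of that group. In this section $\SL_2$ denotes a factor of $\operatorname{Spin}(W_0)$.

\subsection{The local groups}

Let $\mathbf G$ be semisimple and simply connected over $\F_\ell$, with $\ell\neq p$, and let $M$ be $\F_p$ or $A$. The geometric \'etale cohomology of $\mathbf G$ vanishes in degrees one and two. The spectral sequence of the Lang covering gives
\begin{equation}\label{eq:lang}
H^i(\mathbf G(\F_\ell),M)=0\ \ (i=1,2),\qquad H^3(\mathbf G(\F_\ell),M)=H^3_{\text{\'et}}(\mathbf G_{\overline\F_\ell},M)^{\mathrm{Frob}},
\end{equation}
naturally in $\mathbf G$. The group $H^3_{\text{\'et}}$ has one summand $M(-2)$ for each simple factor. For classical types, restriction to a root $\SL_2$ multiplies the corresponding summand by $1$ or $2$.

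\begin{lemma}\label{lem:H3}
For $\ell\ne p$, the map $H^3(G(\Q_\ell),A)\to H^3(\SL_2(\Z_\ell),A)$ is injective.
\end{lemma}

\begin{proof}
We may replace $G$ by the spin group. Our $\SL_2(\Z_\ell)$ fixes a wall of the Bruhat--Tits building. Take an alcove with a face in that wall. Its set $I$ of vertices has at least three elements, and is the set of Frobenius orbits on the absolute affine Dynkin diagram.

For $\emptyset\ne J\subset I$, let $\cP_J$ be the corresponding parahoric group, $T_J$ its maximal abelian $p$-quotient, and $\cP_J^\dagger$ the kernel. Up to groups of pro-order prime to $p$, the group $\cP_J^\dagger$ is as in \eqref{eq:lang}, with diagram the complement of $J$.

Let $\kappa$ be in the kernel of our map. By \eqref{eq:lang}, its restrictions to the $\cP^\dagger_J$ assign an element of $A(-2)$ to each node of the absolute diagram. Since $|I|\ge3$, adjacent nodes lie in the complement of a common $J$. Their elements therefore differ by a unit. The element for our wall is zero and the diagram is connected. So $\kappa$ vanishes on every $\cP_J^\dagger$.

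The building identifies the cohomology of the group with that of the homotopy colimit of the $B\cP_J$. The groups $\cP_J^\dagger$ have no cohomology in degrees one and two. By the Leray spectral sequence, $\kappa$ comes from $H^3(Y,A)$, where $Y=\operatorname{hocolim}_JBT_J$.

Over $\Z_p$, the simple affine coroots generate the cocharacters of the Iwahori torus. They satisfy one relation, with coefficients $1$ and $2$. Hence
\[
T_J=\Bigl(\prod_{j\in J}C_j\Bigr)\Big/C .
\]
Here $C$ and $C_j$ are the $p$-parts of $\F_\ell^\times$ and $\F_{\ell^{|j|}}^\times$, and $C$ embeds in each factor. The homotopy colimit of the $\prod_{j\in J}BC_j$ is the join of the $BC_j$. It is $4$-connected, and it is the fibre of a map $Y\to K(C,2)$. Thus $H_3(Y,\Z)=H_3(K(C,2),\Z)=0$, and $\kappa=0$.
\end{proof}

\subsection{The global group}

Put $R=\Z_{(p)}$, $\Lambda=L\otimes R$ and $G(R)=G(\Q)\cap\OG(\Lambda)$. We use the theory of unimodular forms over local rings \cite{Kl}. It gives Witt's theorem, generation by reflections, and perfectness of the spinor kernel of an isotropic form of rank at least five.

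\begin{lemma}\label{lem:H2}
The map $H_2(\SL_2(R),R)\to H_2(G(R),R)$ is onto.
\end{lemma}

\begin{proof}
All $\OG(\Lambda)$-conjugates of $\SL_2(R)$ are $G(R)$-conjugate, including the other factor. So the cokernel is a module over the elementary abelian $2$-group $\OG(\Lambda)/G(R)$. It vanishes if its coinvariants vanish for each character $\eta$ of this group. It therefore suffices to show that
\[
H_2(\OG(2U\otimes R),\eta)\to H_2(\OG(\Lambda),\eta)
\]
is onto.

Let $\Lambda_1=U\oplus\Lambda_2$ be unimodular, with $\Lambda_2$ of rank $d\ge1$. Consider the $2$-complex whose simplices are sets of isotropic lines with pairwise unit products. Any four vertices have a common neighbour. Indeed, the neighbours of the first are parametrised by $\Lambda_2$. For $d\ge3$, each further vertex excludes at most $p^{d-1}+p^{d/2}<p^d/3$ residues. For $d\le2$ the quadric modulo $p$ is $\mathbb P^1(\F_p)$, $\mathbb P^1(\F_{p^2})$ or $\mathbb P^1(\F_p)^2$, and the assertion is clear. So loops can be shortened to length at most four and then coned off. The complex is simply connected, and its equivariant $H_2$ maps onto that of $\OG(\Lambda_1)$.

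There is one orbit of vertices, with stabiliser $\Lambda_2\rtimes(R^\times\times\OG(\Lambda_2))$. There is one orbit of edges, with stabiliser $\OG(U)\times\OG(\Lambda_2)$. A triangle spans a unimodular isotropic ternary lattice $\Lambda_3$. We examine the spectral sequence $E^1_{a,b}$ of the action in three cases.

\emph{The case $\eta=1$.} Each triangle has an orientation-reversing reflection, so $E^1_{2,0}=0$. The differential on $E^1_{1,1}=R^\times\otimes R$ is multiplication by $\pm2$ and is injective. The central element $2\in R^\times$ acts on $H_1(\Lambda_2)$ and $H_2(\Lambda_2)$ by $2$ and $4$. So the unipotent radical contributes nothing. Thus $H_2(\OG(\Lambda_1))$ is generated by $H_2(\OG(U))$ and $H_2(\OG(\Lambda_2))$.

Applied twice, this reduces $2U\oplus\Lambda_0$ to $2U$ and $\Lambda_0$. If $\Lambda_0=\langle a\rangle\oplus\Lambda_0'$, then $\Lambda_0$ embeds in $2U\oplus\Lambda_0'$. All embeddings of $\Lambda_0$ in $\Lambda$ are conjugate. Induction on the rank of $\Lambda_0$ finishes this case.

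\emph{The case $\eta|_{R^\times}\ne1$.} Take $\Lambda_1=\Lambda$. The normal subgroup $R^\times$ kills the homology of the edge stabiliser. It also kills that of the vertex stabiliser in degrees at most two, except possibly for the coinvariants of $\bigwedge^2\Lambda_2$. These vanish under the spinor kernel of $\Lambda_2$. Only $E^1_{2,0}$ remains. For $\Lambda_3$ we likewise have $E^1_{1,0}=E^1_{0,1}=0$. So the class of each triangle comes from some $\OG(\Lambda_3)$, and $\Lambda_3$ embeds in $2U$.

\emph{The remaining case.} Now $\eta=\det$, since $R^\times$ realises all spinor norms. Take $\Lambda_1=\Lambda$. Reflections in $\Lambda_3^\perp$ kill $E^1_{2,0}$. Also $H_0$ and $H_1$ of $(\OG(\Lambda_2),\det)$ vanish, and the unipotent radical contributes nothing as before. Only $H_2(\OG(\Lambda_2),\det)$ remains. Its image is zero, because a reflection in $U$ centralises $\OG(\Lambda_2)$.
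\end{proof}

\begin{thm}\label{thm:detect}
Under the hypotheses of Proposition \ref{prop:detect}, we have $\alpha\in\F_p\,\omega$.
\end{thm}

\begin{proof}
We may replace $\Gamma$ by $\Gamma\cap G(\Q)$. By Kneser's theorem and Lemma \ref{lem:K}, $H_1(\Gamma,R)=0$. So we may view $\alpha$ in $H^2(\Gamma,A)=\Hom(H_2(\Gamma,R),A)$.

Let $\Sigma\not\ni p$ be a finite set of primes, and put $\cG=\prod_{\ell\in\Sigma}G(\Q_\ell)\times\prod_{\ell\notin\Sigma}K_\ell$. By Corollary \ref{cor:allq}, $\alpha$ gives an element of $\HH(A)^{\cG}$. Its obstruction in \eqref{eq:HS} restricts to zero on $K$. No factor of $\cG$ has a non-trivial $p$-quotient, so the obstruction vanishes by K\"unneth and Lemma \ref{lem:H3}. Hence $\alpha$ extends to $G(\Q)\cap\cG$, up to a class from $H^2(K,A)=H^2(K_p,A)$. Such a class extends as well. Letting $\Sigma$ grow, we see that $\alpha$ kills the kernel of $H_2(\Gamma,R)\to H_2(G(R),R)$.

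Let $z\in H_2(\Gamma,R)$ with $\omega(z)=0$. By Lemma \ref{lem:H2}, its image comes from some $z'\in H_2(\SL_2(R),R)$. The Euler class vanishes on $z'$. The image of $z$ in $H_2(\SL_{n+2}(\Q),R)=K_2(\Q)\otimes R$ is zero, since $K_2(\Z)=\Z/2$. This image is twice the standard image of $z'$, so the tame symbols of $z'$ vanish. By Hutchinson \cite[\S6]{Hu}, the Euler class and the tame symbols detect $H_2(\SL_2(R),R)$. So $z'=0$ and $\alpha(z)=0$.

Finally, $\omega\colon H_2(\Gamma,R)\to R$ is onto. Indeed, by Deligne \cite{De}, $\omega$ is non-zero modulo $p$ on every finite index subgroup of $\operatorname{Sp}_4(\Z)$, and such a subgroup maps to $\Gamma$. Thus $\alpha\in\F_p\,\omega$.
\end{proof}

\section{Galois representations}\label{sec:galois}

Let $X$ be the canonical model over $\Q$ of $\Gamma\backslash\D$. The reflection $\iota$ acts on it. Put
\[
H=H^2(X_{\overline\Q},\mu_p)\simeq H^2(\Gamma,\F_p).
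\]
Write $\varepsilon$ for the cyclotomic character modulo $p$, and $I_p$ for an inertia group at $p$.

We use the following facts from \cite{FL,FM}. For a smooth proper scheme over $\Z_p$ or $W(k)$ and $i\le2$, the group $H^i_{\text{\'et}}$ modulo $p$ corresponds to the filtered module $H^i_{\mathrm{dR}}$ of the special fibre. The correspondence is functorial and respects cup products and divisor classes. Subquotients correspond to subquotients, and morphisms are strict for the filtrations. A character constituent restricts to $\varepsilon^{-j}$ on $I_p$, with $0\le j\le i$. A subquotient has the single Hodge weight $j$ if and only if $I_p$ acts on it by $\varepsilon^{-j}$, and this can be checked on constituents.

\subsection{Products of modular curves}

Use tube coordinates $(\tau,z,\sigma)$ on $\D$, with $z\in L_0\otimes\mathbb C$. The space $W_0$ cuts out $z=0$. Its first factor $\SL_2$ acts on $\tau$ and stabilises $P$. Let $\cN$ be the unipotent radical of the stabiliser of $P$. It is a Heisenberg group, whose centre lies in the second factor and translates $\sigma$. The $S$-integral split spaces containing $P$ are the $uW_0$ with $u\in\cN(\Q)$ integral at $S$.

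From now on, $u$ denotes an element of $\cN(\Z_{(p)})$. Since $u$ commutes with the centre, the map $(\tau,\sigma)\mapsto u(\tau,0,\sigma)$ is one component of a morphism of Shimura varieties over $\Q$,
\[
j_u\colon Y(M)\times Y_1(M)\to X .
\]
Here $M$ is sufficiently divisible, and may be taken prime to any finite set of primes at which $u$ is integral. We always take $p\nmid M$. The curve $Y(M)$ is the disconnected curve of full level, and we use the model of $Y_1(M)$ on which $\infty$ is rational.

The other components, and the diamond operators of $Y_1(M)$, are represented by diagonal elements of $(\GL_2\times_{\det}\GL_2)(\hat\Z)$. These lie in the level group of $X$ and normalise $\cN(\A_f)$. So they replace $u$ by another element of $\cN(\Q)$ that is integral at the same primes. For $\alpha\in H$ put
\[
\alpha_u=j_u^*\alpha\in H^1(Y(M)_{\overline\Q},\F_p)\otimes H^1(Y_1(M)_{\overline\Q},\F_p)(1).
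\]
Note that $\omega_u=0$.

\begin{lemma}\label{lem:rho}
Let $q\equiv1\bmod p$ and let $\chi_1$ be cuspidal at $q$. Let $\rho$ be a constituent of $e_{\chi_1}H^1(Y(M)_{\overline\Q},k)$. Then $\rho$ has dimension two and $\det\rho|_{I_p}=\varepsilon^{-1}$. Its restriction to a decomposition group at $q$ is irreducible, with image of order prime to $p$.
\end{lemma}

\begin{proof}
The projector lifts to characteristic zero, where only cusp forms that are supercuspidal at $q$ contribute. As $q$ is odd, their Galois representations at $q$ are induced from characters $\theta\ne\theta^c$ of quadratic extensions $F/\Q_q$ \cite{Car}. The character $\theta/\theta^c$ factors through $F^\times/\Q_q^\times$, whose pro-order divides $2(q+1)q^\infty$. So it remains non-trivial modulo $p$.
\end{proof}

\begin{prop}\label{prop:galois}
The Galois group of $\Q$ acts trivially on $H/\F_p\,\omega$. In particular, every $\alpha_u$ is Galois invariant.
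\end{prop}

\begin{proof}
Let $S\ni p$ be finite. Choose $q\notin S$ with $q\nmid2\det L$ that splits completely in $\Q(\mu_p)$ and in the splitting field of $H$. By Theorem \ref{thm:detect} in case b), the equivariant maps $\alpha\mapsto e_\chi\alpha_u$ and $\alpha\mapsto e_\chi(\iota\alpha)_u$ are jointly injective on $H/\F_p\,\omega$. Here $u$ is $S$-integral and $\chi$ is cuspidal at $q$. Taking $S=\{p,\ell\}$ shows that $H/\F_p\,\omega$ is unramified at every $\ell\ne p$.

Every constituent $\eta$ over $k$ occurs in some $\rho_1\otimes\rho_2(1)$, with $\rho_i$ as in Lemma \ref{lem:rho}. The decomposition group at $q$ acts semisimply on this product, with at most one invariant line. It acts trivially on $\eta$. So $\eta$ is a character.

The product is semisimple as a global representation because $p\ge5$ \cite{Se94}. Hence $\rho_2(1)\simeq\rho_1^\vee\otimes\eta$, and determinants give $\eta^2|_{I_p}=1$. But $\eta|_{I_p}\in\{\varepsilon^{-1},1,\varepsilon\}$, so $\eta|_{I_p}=1$. Thus $H/\F_p\,\omega$ has a single Hodge weight and is also unramified at $p$. Minkowski's theorem finishes the proof.
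\end{proof}

\subsection{Extension to the boundary}

Choose a neat normal subgroup $\Gamma'\le\Gamma$ defined by a level structure at $3$ on the spin similitude group. By \cite[Thms.~1, 2]{MP}, the variety $\Gamma'\backslash\D$ has a smooth projective toroidal compactification $\overline X$ over $W(k)$. We take its boundary to have strict normal crossings.

\begin{lemma}\label{lem:extend}
The pullback of any $\alpha\in H$ extends to an $I_p$-invariant class $\bar\alpha$ on the geometric generic fibre of $\overline X$.
\end{lemma}

\begin{proof}
We first show that the residues along the open boundary divisors vanish. Over a zero-dimensional cusp, the residue is a contraction of the restriction of $\alpha$ to the lattice of translations. That restriction is an alternating form modulo $p$. By strong approximation it is invariant under the spinor kernel of the Lorentzian lattice modulo $p$. So it is zero.

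Over a one-dimensional cusp, the divisor $B$ is a torsor under an abelian scheme over a modular curve $Y$ of level prime to $p$. The first cohomology of the fibre is $\F_p^2\otimes\F_p^{n-2}$, with monodromy $\SL_2(\F_p)$. So the residue lies in $H^1(B,\F_p)=H^1(Y,\F_p)$. By the Gysin sequence it is killed by the Euler class of the normal bundle. On the fibres this class is non-zero modulo $p$, and it spans a trivial direct summand of the local system $\bigwedge^2(\F_p^2\otimes\F_p^{n-2})$. So the residue is zero.

Any extension generates a representation of $I_p$ whose constituents are trivial, by Proposition \ref{prop:galois} and because boundary divisors and $\omega$ are invariant. It has a single Hodge weight, so $I_p$ acts trivially on it.
\end{proof}

After deepening the level, $j_u$ extends to a toric blow-up of the compactified product. So $\alpha_u$ is cuspidal in both variables. By Poincar\'e duality it is a Galois equivariant map
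\[
A_u\colon H^1(X(M)_{\overline\Q},\F_p)\to H^1(X_1(M)_{\overline\Q},\F_p).
\]
On the first step of the Hodge filtration it induces a map between cusp forms of weight two over $\F_p$. With $s=e^{2\pi i\sigma}$, write this map as
\[
h\mapsto\sum_{m\ge1}\langle a_m(\alpha,u),h\rangle\,s^m,\qquad a_m(\alpha,u)\in H^1(X(M)_{\F_p},\cO).
\]
Enlarging $M$ is injective on these groups, since the geometric covering groups have no quotient of order $p$. We use the same notation on each geometric component.

\begin{lemma}\label{lem:hecke}
Let $\alpha\in H$.
\begin{enumerate}
\item[a)] If $a_m(\alpha,u)=0$ for all $m$ prime to $p$, then $\alpha_{uW_0}$ is $q$-degenerate for every $q\equiv1\bmod p$.
\item[b)] Let $\ell\ne p$ be a prime dividing $m$. Suppose that $a_d(\alpha,u)=0$ for all proper divisors $d$ of $m$ and all $\ell$-integral $u$. Then $a_m(\alpha,u)=0$ for these $u$.
\end{enumerate}
\end{lemma}

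\begin{proof}
a) The forms in the image are killed by $s\,d/ds$. This operator is injective in weight two for $p\ge5$ \cite{Ka}, so they vanish. By strictness, the image of $A_u$ has Hodge weight zero and is unramified at $p$. By Lemma \ref{lem:rho} it is killed by every $e_{\chi_2}$.

b) Take $\ell\nmid M$, and add up the images of $A_u$ and its diamond translates. The sum is stable under the Galois group and the diamond operators. By Eichler--Shimura it is stable under $T_\ell$. So is the corresponding space of cusp forms. For $g$ in this space,
\[
a_m(g)=a_{m/\ell}(T_\ell g)-\ell\,a_{m/\ell^2}(\langle\ell\rangle g)=0.\qedhere
\]
\end{proof}

\section{Fourier--Jacobi coefficients}\label{sec:FJ}

Put $t=e^{2\pi i\tau}$ and $\zeta^x=e^{2\pi i(x,z)}$. A \emph{polar part of index $m\geq1$} is a series
\[
\Phi=\sum_{j\in\Z,\ x\in L_0'}c(j,x)\,t^j\zeta^xs^m,\qquad c(j,x)\in k,
\]
which is invariant under $\cN(\Z)$ and under $x\mapsto-x$, and on whose support $Q(x)-jm$ is positive and bounded.

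For $u\in\cN(\Z_{(p)})$, let $\Phi_u$ be the coefficient of $s^m$ in $(\Phi\circ u)|_{z=0}$. It is a Laurent series over $k$ in a root of $t$. Attach the series $\Phi_{\gamma^{-1}u\gamma}$ to the cusp $\gamma\infty$, for $\gamma\in\SL_2(\Z)$. These principal parts define a class $[\Phi]_u$ in $H^1(\cO)$ of the connected curve of level $M$ over $k$.

\begin{prop}\label{prop:FJ}
For $\alpha\in H$ and $m\ge1$, there is a polar part $\Phi$ of index $m$ with $a_m(\alpha,u)=[\Phi]_u$ for all $u$.
\end{prop}

\begin{proof}
The invariant class $\bar\alpha$ of Lemma \ref{lem:extend} corresponds to an element of $\operatorname{Fil}^1H^2_{\mathrm{dR}}(\overline X_k)$. Let $\mathcal T$ be the resulting torsor under $\Omega^1(\log)$. We trivialise it in two ways, using the boundary charts of \cite{MP}.

Let $\overline B$ be the boundary divisor of $P$ and $B\to Y$ its open part. The torus attached to the centre of $\cN$ grades the formal neighbourhood of $\overline B$, compatibly on all charts. Its Euler field is $s\,\partial/\partial s$. Contract $\mathcal T$ with this field and take the coefficient of $s^m$. The result is a torsor under a line bundle that is ample on the fibres of $B\to Y$. These fibres are abelian varieties and $Y$ is affine. So the torsor has a section over $B$.

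Now take a cusp $\gamma\infty$ of $Y$. The completion of $\overline X_k$ over the corresponding zero-dimensional cusp is covered by a formal torus embedding $\mathfrak T$, whose fan decomposes the positive cone. By convexity, $H^1(\mathfrak T,\cO)=0$, and global functions have Fourier expansions supported in the closed cone. (See the computation for formal torus embeddings in \cite{HLTT}.) Since $\Omega^1(\log)$ is free on $\mathfrak T$, the torsor $\mathcal T$ has a section there.

Where both are defined, the two sections differ by a formal series in the monomials $t^j\zeta^xs^m$. Let $\Phi^\gamma$ be its part with $Q(x)>jm$. This part does not depend on the section over $\mathfrak T$. It is therefore invariant under $\cN(\Z)\cap\Gamma'$. Modulo this group $x$ lies in a bounded set, and the difference has poles of bounded order on each chart. So $Q(x)-jm$ is bounded on the support.

Pull this construction back to a toric blow-up of the compactified product attached to $u$. The Euler field is compatible with $s\,\partial/\partial s$, because $u$ commutes with the centre. By K\"unneth, the coefficient of $s^m$ in the contracted torsor has class $a_m(\alpha,u)$ on the first curve. The first section trivialises it on the open curve. The second is defined along the whole exceptional fibre over $(\gamma\infty,\infty)$. So it descends to the completion of the product at that point, and trivialises the torsor at the cusp. Terms with $Q(x)\le jm$ restrict to power series in a root of $t$. With a suitable sign, $a_m(\alpha,u)$ is thus represented by the principal parts of the $(\Phi^\gamma)_{\gamma^{-1}u\gamma}$.

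The class $\alpha$ is invariant under $\SL_2(\Z)\ltimes\cN(\Z)$. So every translate of the family $(\Phi^\gamma)_\gamma$ under this group has the same property. The action factors through a finite $\{2,3\}$-group. Averaging gives a polar part $\Phi$.
\end{proof}

A polar part $\Phi$ of index one is a finitely supported even function $c$ of $x+L_0\in L'/L$ and $Q(x)-j>0$. If it has coefficients in $\F_p$, put
\[
Z(\Phi)=\tfrac12\sum_{\mu,d}c(\mu,d)\,Z(\mu,d)\in H,\qquad
\Phi|T_m=\sum_{ad=m}\ \sum_{b\bmod d}\Phi\Bigl(\frac{a\tau+b}d,az,m\sigma\Bigr).
\]

\begin{lemma}\label{lem:heegner}
We have $a_m(Z(\Phi),u)=\pm[\Phi|T_m]_u$, with a universal sign.
\end{lemma}

\begin{proof}
Lift $c$ to an integer-valued function. Components that contain the surface contribute multiples of $\omega_u=0$. The others cut out modular correspondences. We compute their action on a holomorphic differential $h$ in characteristic zero.

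Near a zero-dimensional cusp, the branches are $t^j\zeta^xs^d=1$ with $d\ge1$, and have multiplicity $c(x,Q(x)-jd)$. On the surface, such a branch reads $\xi w^{-\nu}s^d=1$. Here $w$ is the parameter at a cusp of the first curve and $\xi$ is a root of unity. The branch meets the surface only if $\nu>0$. The trace of $h$ along it is
\[
\operatorname{Res}_{w=0}\Bigl(h\cdot d\sum_{a\ge1}(\xi w^{-\nu}s^d)^a\Bigr)\frac{ds}s,
\]
where $d$ is the integer above. This expression vanishes for $\nu\le0$. The terms of index $m$ in
\[
\sum_{j,x,d}c(x,Q(x)-jd)\,d\sum_{a\ge1}(t^j\zeta^xs^d)^a
\]
form $\Phi|T_m$. Summing over the cusps gives the formula.
\end{proof}

\begin{lemma}\label{lem:avoid}
Let $\Phi$ be a polar part of index $m$ prime to $p$, and let $\ell\ne p$. If $[\Phi]_u=0$ for all $\ell$-integral $u$, then $[\Phi]_u=0$ for all $u$.
\end{lemma}

\begin{proof}
The centre of $\cN$ only multiplies $[\Phi]_u$ by roots of unity. Replacing $L_0$ by $L_0(m)$, we may therefore assume $m=1$. By Lemma \ref{lem:heegner} the hypothesis is defined over $\F_p$. So we may assume that $\Phi$ has coefficients in $\F_p$.

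For each $\ell$-integral $u$, there is a modular function $f_u$ over $k$ with the principal parts that define $[\Phi]_u$. Let $d$ be prime to $p$, and let $g$ run over the integral matrices of determinant $d$ modulo $\SL_2(\Z)$, viewed in $\GL(P)$. Then $gug^{-1}$ is again integral at $\ell$ and $p$. The function $\sum_gf_{gug^{-1}}(g\tau)$ has the principal parts that define $[\Phi|T_d]_u$.

Hence $a_d(Z(\Phi),u)=0$ for all $d$ prime to $p$ and all $\ell$-integral $u$. The class $Z(\Phi)$ is fixed by $\iota$. By Lemma \ref{lem:hecke} a) and Theorem \ref{thm:detect} in case b), with $S=\{p,\ell\}$, it is a multiple of $\omega$. So $[\Phi]_u=\pm a_1(Z(\Phi),u)=0$ for all $u$.
\end{proof}

\section{Results on special divisors}

\subsection{The case of two hyperbolic splits}\label{ss:split}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $\alpha\in H$. By Proposition \ref{prop:FJ} and Lemma \ref{lem:heegner}, the family $(a_1(\alpha,u))_u$ is a $k$-linear combination of the families attached to the $Z(\mu,m)$. All these families are defined over $\F_p$. After subtracting an $\F_p$-linear combination of the $Z(\mu,m)$, we may assume $a_1(\alpha,u)=0$ for all $u$.

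We show by induction that $a_m(\alpha,u)=0$ for all $u$ and all $m$ prime to $p$. For $m>1$, choose a prime $\ell\mid m$. Lemma \ref{lem:hecke} b) gives the assertion for $\ell$-integral $u$. Proposition \ref{prop:FJ} and Lemma \ref{lem:avoid} extend it to all $u$. Now Lemma \ref{lem:hecke} a) and Theorem \ref{thm:detect} in case c), with $S=\{p\}$, give $\alpha\in\F_p\,\omega$. This proves the first assertion.

The same classes span $H^2(\Gamma(L),\F_p)$, and they lift to $\Z$. Also $H_1(\Gamma(L),\Z_{(p)})=0$. Hence $H_2(\Gamma(L),\Z_{(p)})$ is free, and $\omega$ and the $Z(\mu,m)$ generate its dual. So $\Theta$ is injective with saturated image.

Suppose a rational combination of Fourier coefficients kills the image. The corresponding combination of $\omega$ and the $Z(\mu,m)$ is torsion in cohomology. It is then torsion in the Picard group, since the first Betti number is zero. By the converse theorem \cite[Thm.~1.1]{Me}, a multiple of this relation comes from a Borcherds product. By the residue theorem, the combination of coefficients kills all of $M^0_L(\Q)$. So $\Theta$ is onto.
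\end{proof}

\subsection{The case of an arbitrary lattice}\label{ss:general}

Now let $L$, $N$ and $p$ be as in Theorem \ref{thm:main}. The lattice $L[1/N]$ is unimodular of Witt index two. So it equals $(2U\oplus L_0)[1/N]$ for an even lattice $L_0$ whose determinant divides a power of $N$. For $\ell\mid N$, let $C_\ell\le G(\Q_\ell)$ be the image of $\SL_2(\Z_\ell)^2\subset\operatorname{Spin}(W_0)(\Q_\ell)$.

\begin{lemma}\label{lem:fixed}
If $p\nmid\ell(\ell^2-1)$, then every non-zero smooth $k$-representation $\pi$ of $G(\Q_\ell)$ has a non-zero vector fixed by $C_\ell$.
\end{lemma}

\begin{proof}
Since $\dim V\ge9$, we can write $V_{\Q_\ell}=U\oplus V_1$ with $W_0\subset V_1$. Restrict $\pi$ to the unipotent radical, isomorphic to $V_1$, of the stabiliser of an isotropic line in $U$. If this group acts trivially, then so does $G(\Q_\ell)$. Otherwise a twisted Jacquet module $\pi_\xi$ is non-zero for some $0\ne\xi\in V_1$. By Witt's theorem, we may assume that the projection of $\xi$ to $W_0$ is anisotropic. The stabiliser of $\xi$ in $\operatorname{Spin}(W_0)$ is then a diagonal $\SL_2$, and it acts on $\pi_\xi$ with $-1$ acting trivially.

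The space $\pi_\xi$ has a non-zero vector $v$ fixed by the diagonal torus of $\SL_2(\Z_\ell)$. This is clear if $\SL_2$ acts trivially. Otherwise $\pi_\xi$ has a non-zero Whittaker quotient, and the torus modulo $\pm1$ permutes the non-trivial additive characters freely.

By smoothness, $v$ is fixed by the common stabiliser of two vertices $x,y$ that lie far out in opposite directions on the standard apartment of the tree. Let $C$ be the image of $\operatorname{Stab}(x)\times\operatorname{Stab}(y)$. For suitable parities of $x$ and $y$, it is conjugate to $C_\ell$. The stabiliser $C_\xi$ fixes $v$.

View $\pi$ as the compactly supported sections of a sheaf on $V_1$ with stalks $\pi_\xi$. Restriction to the compact orbit $C\xi$ maps $\pi$ onto $\operatorname{Ind}_{C_\xi}^C\pi_\xi$. This has non-zero $C$-invariants. Since $C$ has pro-order prime to $p$, so does $\pi$.
\end{proof}

\begin{proof}[Proof that iv) implies i), ii) and iii) in Theorem \ref{thm:main}]
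As $24\mid N$, spinor norms show that $\Gamma(N)\le G(\Q)$. The group $\prod_{\ell\mid N}G(\Q_\ell)$ acts smoothly on
\[
\HH_N=\varinjlim_aH^2(\Gamma(N^a),k).
\]
Let $\mathbf S$ be the subrepresentation generated by $\omega$ and the divisors $Z(\mu,m)$ of the lattices $L_a=2U\oplus N^aL_0$, for $a\geq1$. Put $C=\prod_{\ell\mid N}C_\ell$.

We claim that $\HH_N^C\subset\mathbf S$. Let $\Gamma_a=\Gamma(L_a)\cap\SO(L_a)$. At $\ell\mid N$, an element of $\Gamma_a$ is an isometry of $2U\otimes\Z_\ell$ times an element that tends to $1$ as $a\to\infty$. For large $a$ its spinor norm is thus a unit at every prime and is positive, hence trivial. So at the primes dividing $N$, the closure of $\Gamma_a$ lies in $C$ times an arbitrarily small open subgroup, and its pro-order is prime to $p$. At the other primes it agrees with the closure of $\Gamma(N)$. Hence a $C$-fixed class comes from $H^2(\Gamma_a,k)$ for large $a$. Theorem \ref{thm:split} for $L_a$ proves the claim.

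Taking $C$-invariants is exact, so $(\HH_N/\mathbf S)^C=0$. Lemma \ref{lem:fixed}, applied at one prime after another, gives $\HH_N=\mathbf S$. The index of $\Gamma(N^a)$ in $\Gamma(N)$ is prime to $p$, and transfer preserves combinations of special divisors. This proves i).

In particular, $\Pic Y_L(N)\to H^2(Y_L(N),\F_p)$ is onto. The Bockstein sequence gives ii), and the Kummer sequence gives iii).
\end{proof}

\subsection{The exceptional primes}\label{ss:exceptional}

\begin{proof}[Proof that each of i), ii) and iii) implies iv)]
All varieties and coverings below are defined over the maximal abelian extension of $\Q$ unramified at $p$. So $I_p$ acts on their cohomology.

Apply the previous argument with a large auxiliary prime in place of $p$. It shows that $H^2(Y_L(N),\Q)$ is spanned by divisor classes defined over that field. By Kneser's theorem $H^1(\Gamma(N),\F_p)=0$, so $H^2(Y_L(N),\Z_p)$ is torsion-free. Each of i), ii) and iii) implies that it maps onto $H^2(Y_L(N),\F_p)$. So $I_p$ acts on the latter by $\varepsilon^{-1}$. Assuming $p\mid\ell^2-1$ for some $\ell\mid N$, we construct a non-zero subquotient with trivial action.

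The closure of $\Gamma(N)$ in $G(\Q_\ell)$ is pro-$\ell$ and so fixes an alcove. As in Lemma \ref{lem:H3}, the stabiliser $\cP$ of some face of this alcove contains a conjugate of a factor $\SL_2(\Z_\ell)$ of $C_\ell$. Let $F$ be the quotient of $\cP$ by its pro-$\ell$ radical. Let $\Gamma''\supset\Gamma(N)$ be the congruence group obtained by changing the level at $\ell$ to $\cP$, and let $\Gamma'$ be the kernel of $\Gamma''\to F$.

A stable lattice gives $\Gamma''\to\SL_m(\Z)$, where we may take $m$ as large as we like. By \eqref{eq:lang}, $H^3(\SL_m(\F_\ell),\F_p)=\F_p$. A generator pulls back to a class $\kappa\in H^3(\cP,\F_p)=H^3(F,\F_p)$. The representation of $\SL_2(\Z_\ell)$ modulo $\ell$ has two standard constituents and otherwise trivial ones. So $\kappa$ restricts to twice a generator, and $\kappa\neq0$.

On the other hand, $H^3(\SL_m(\Z),\F_p)=0$, because $K_2(\Z)=\Z/2$ and $K_3(\Z)=\Z/48$. So $\kappa$ vanishes on $\Gamma''$. Since $H^1(\Gamma',\F_p)=0$, the Hochschild--Serre differential
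\[
H^2(\Gamma',\F_p)^F\to H^3(F,\F_p)
\]
is non-zero. It is $I_p$-equivariant for the trivial action on the target.

Finally, $\Gamma'\cap\Gamma(N)$ has $\ell$-power index in both groups. So the source embeds equivariantly in $H^2(\Gamma(N),\F_p)$. As $\varepsilon|_{I_p}\ne1$, this is a contradiction.
\end{proof}

\end{document}
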